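\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\rb}{{\rm b}}
\newcommand{\re}{{\rm e}}
\newcommand{\ap}{{\rm ap}}
\newcommand{\lin}{{\rm lin}}
\newcommand{\wt}{\widetilde}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
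\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\allowdisplaybreaks

\title[Instability of MHD Couette flow]{Nonlinear instability of Couette flow for
two-dimensional MHD equations above the $\nu^{1/6}$ scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In this paper, we prove a lower bound for the transition threshold of Couette flow in a
constant horizontal magnetic field $(\beta,0)$, for the incompressible MHD equations on
$\T\times\R$ with viscosity and resistivity equal to $\nu$. For every $\beta\ne0$, every $N$
and every $0<\gamma<1/6$, we construct perturbations of size $\nu^\gamma$ in $H^N$ for which
the mean shear changes sign and reaches the size $\nu^{-\gamma}$, and for which inviscid
damping fails at every algebraic rate. Thus no amount of Sobolev regularity brings the
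threshold exponent below $1/6$. The instability is an echo chain that passes through the mean
flow and gains a factor of order $\eps^2t$ at each step, where $\eps$ is the amplitude of the
perturbation. The proof uses an exponentially accurate approximate solution, built in
coordinates attached to the magnetic field lines, and a weighted energy estimate for a good
unknown.
\end{abstract}
\maketitle

\section{Introduction}

Let $\T=\R/(2\pi\Z)$. We study the incompressible MHD equations on $\T\times\R$ with equal
viscosity and resistivity $\nu>0$:
\begin{equation}\label{eq:MHD}
\begin{cases}
\p_tU+U\cdot\nabla U+\nabla P=\nu\Delta U+B\cdot\nabla B,\\
\p_tB+U\cdot\nabla B=\nu\Delta B+B\cdot\nabla U,\\
\diver U=\diver B=0.
\end{cases}
\end{equation}
The unknowns are the velocity $U$, the magnetic field $B$ and the total pressure $P$. For each
$\beta\ne0$, the pair $U=(y,0)$, $B=(\beta,0)$ is a steady state. With $e_1=(1,0)$, the
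perturbations $u=U-(y,0)$ and $b=B-(\beta,0)$ solve
\begin{equation}\label{eq:pert}
\begin{cases}
(\p_t+y\p_x-\nu\Delta)u+u^2e_1-\beta\p_xb+\nabla P=b\cdot\nabla b-u\cdot\nabla u,\\
(\p_t+y\p_x-\nu\Delta)b-b^2e_1-\beta\p_xu=b\cdot\nabla u-u\cdot\nabla b,\\
\diver u=\diver b=0,\qquad (u,b)|_{t=0}=(u_{\rm in},b_{\rm in}).
\end{cases}
\end{equation}

The transition threshold problem, as formulated by Bedrossian--Germain--Masmoudi \cite{BGM17},
asks for the smallest $\gamma$ such that perturbations much smaller than $\nu^\gamma$ in a given
norm stay close to the laminar flow. A stability theorem bounds this exponent from above. A
bound from below requires the construction of unstable solutions.

Without a magnetic field, Gevrey perturbations of two-dimensional Couette flow are stable
uniformly in $\nu$ \cite{BM15,BMV16}. In Sobolev spaces, stability was proved at the size
$\nu^{1/2}$ by Bedrossian--Vicol--Wang \cite{BVW18}, and at the size $\nu^{1/3}$ by
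Masmoudi--Zhao \cite{MZ22} and Wei--Zhang \cite{WZ23}. The main obstruction is the repetition of
the Orr mechanism along a chain of echoes. Deng--Masmoudi \cite{DM23} constructed such chains
for the Euler equations, and Deng--Zillinger \cite{DZ21} found them in the linearization around
a wave. Bedrossian \cite{Bed21} constructed nonlinear plasma echoes from small Sobolev data. For
viscous instability at low regularity, see Li--Masmoudi--Zhao \cite{LMZ24}.

For MHD Couette flow, the first threshold estimate is due to Liss \cite{Lis20} in three
dimensions. For \eqref{eq:pert}, Dolce \cite{Dol24} reached the exponent $2/3$, Wang--Zhang
\cite{WZ26} reached $1/2$, and Knobel \cite{Kno25} reached $1/3$ with a logarithmic loss.
Wu--Yu--Zhu \cite{WYZ} removed the logarithm. In the case of equal coefficients, their result
states that if $N>10$, $|\beta|\ge2/3$, $0<\nu\le1$ and
$\eps=\|(u_{\rm in},b_{\rm in})\|_{H^N}\le\delta_N\nu^{1/3}$, then for all $t\ge0$,
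\begin{equation}\label{eq:WYZ}
\|(u_0,b_0)(t)\|_{H^N(\R)}\le C_N\eps,\qquad
\|(u^2,b^2)(t)\|_{L^2}\le C_N\eps(1+t)^{-1}.
\end{equation}
Here $f_0(y)=\frac1{2\pi}\int_\T f\dd x$ is the horizontal mean.

Instability has been shown in other regimes. Norm inflation occurs when the resistivity is much
smaller than the viscosity \cite{KnoNR,DKZ}. Closest to our work, Knobel--Zillinger \cite{KZ23}
found echo chains for the inviscid resistive equations in a simplified linearization around a
traveling wave, with the horizontal means held fixed. For the ideal equations, Knobel
\cite{KnoIdeal} proved Gevrey stability up to times of order $\eps^{-1}$, together with linear
growth of the vorticity and current. For the different equilibrium $U=0$, $B=(y,0)$,
Masmoudi--Zhao \cite{MZ26} recently found a sharp threshold for enhanced dissipation. To our
knowledge, no positive lower bound was known for the Sobolev threshold of \eqref{eq:pert}.

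Our main result gives such a bound. It holds for every nonzero field and at every level of
Sobolev regularity.

\begin{theorem}\label{thm:main}
Let $\beta\ne0$, $N\in\mathbb N$, $0<\gamma<1/6$ and $\delta>0$. For every sufficiently small
$\nu>0$, there are smooth divergence-free data with
\begin{equation}\label{eq:data}
\|(u_{\rm in},b_{\rm in})\|_{H^N}\le\nu^\gamma
\end{equation}
and times $\nu^{-2\gamma}\le t'\le t''\le\nu^{-2\gamma-\delta}$ such that the solution of
\eqref{eq:pert} satisfies
\begin{gather}
\inf_y\p_yu_0^1(t',y)\le-\nu^{-\gamma},\qquad
\sup_y\p_yu_0^1(t',y)\ge\nu^{-\gamma},\label{eq:reversal}\\
\|u^2(t'')\|_{L^2}\ge\nu^{\gamma+\delta},\qquad
\|b^2(t'')\|_{L^2}\ge\nu^{\gamma+\delta}.\label{eq:echo}
\end{gather}
\end{theorem}

By \eqref{eq:reversal}, the mean shear $1+\p_yu_0^1$ changes sign and becomes much stronger than
the shear of the Couette flow. By \eqref{eq:echo}, the vertical components return, after a long
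time, to almost the full size allowed for the data. Both estimates in \eqref{eq:WYZ} therefore
fail, even in low norms.

\begin{corollary}\label{cor:threshold}
Fix $\beta\ne0$ and $N\in\mathbb N$. Let $\gamma_*$ be the infimum of all $\gamma>0$ with the
following property. There are $C,a>0$ such that, for all small $\nu$ and all smooth data
satisfying \eqref{eq:data}, at least one of the bounds
\begin{equation}\label{eq:weakstab}
\sup_{t\ge0}\|\p_yu_0^1(t)\|_{L^\infty}\le C,\qquad
\sup_{t\ge0}\,(1+t)^a\|u^2(t)\|_{L^2}\le C\nu^\gamma
\end{equation}
holds. Then $\gamma_*\ge1/6$. If $N>10$ and $|\beta|\ge2/3$, then $1/6\le\gamma_*\le1/3$.
\end{corollary}

\begin{remark}
The amplification used below disappears for $\gamma>1/6$. This suggests that $1/6$ is the exact
exponent, but we do not prove a matching stability theorem. We treat only equal viscosity and
resistivity. We do not claim that the $L^2$ norm of the perturbation grows, or that the flow
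fails to relax at later times.
\end{remark}

We now describe the mechanism. Take an Alfv\'en wave of amplitude $\eps$ with horizontal
wavenumbers $k_1>\dots>k_K$. Add a tiny mean flow with vertical frequency $T$ and complex
amplitude $\zeta$. The mean flow slides the field lines past each other by $\int\zeta\dd t$, and
so modulates the wave at the frequency $T$. At the time $t_j=T/k_j$, the modulated mode $k_j$
passes through its critical time and its horizontal component changes sign. The pressure
transfers momentum to the mean flow, with the result
\begin{equation}\label{eq:kick}
\zeta(t_j+0)\approx\zeta(t_j-0)-\frac{\ii k_j\eps^2}{\beta}\int_0^{t_j}\zeta\dd t.
\end{equation}
Each echo thus multiplies $\zeta$ by a constant times $R=\eps^2T/\beta$. Diffusion allows any
$T\ll\nu^{-1/3}$, so $R$ can be a positive power of $1/\nu$ when $\eps=\nu^\gamma$ with
$\gamma<1/6$. A fixed number of echoes then overcomes the factor $T^{-N}$ which \eqref{eq:data}
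imposes on the initial mean flow. In contrast with the chains of \cite{DM23,KZ23}, every step
passes through the horizontal mean.

The main difficulty is that $\eps T\gg1$. The vorticity and current are large, and the standard
energy estimate loses a factor $\exp(C\eps T^2)$. We first rescale so that $\beta$ is a small
power of $T$, and then argue in two steps.

In the first step, we use the magnetic flux as the vertical coordinate and the area swept along
a field line as the horizontal one. This removes all the transport terms except the one by the
mean flow. We can then control an expansion in the amplitude up to the order
$M\approx\beta^{2/5}/\eps$, which gives an approximate solution with error essentially $2^{-M}$.

In the second step, we show that the linearization around this solution amplifies errors by at
most $\exp(C\beta^{11/30}/\eps)$. This uses a good unknown, and the fact that only one of the two
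Elsasser fields has a large gradient. Since $11/30<2/5$, the true solution follows the
approximate one.

Several ingredients are adapted from earlier work. The use of high order approximate solutions
to prove instability goes back to Grenier \cite{Gre00}. Coordinates attached to field lines are
classical; see \cite{CEH} for a recent use. The identity for the mean flow is in the spirit of
the Lagrangian mean theory of Andrews--McIntyre \cite{AM78}. The good unknown is of Alinhac type
\cite{Ali89}, and is the analogue around a wave of the adapted velocity of
\cite{KnoNR,KnoIdeal,WYZ}. The arctangent multipliers are variants of those in
\cite{BGM17,BVW18}.

The paper is arranged as follows. Section~\ref{sec:reduction} reduces Theorem~\ref{thm:main} to
two propositions. Section~\ref{sec:equations} derives the equations along the field lines, and
Section~\ref{sec:formal} estimates their formal solution. The echo chain is computed in
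Section~\ref{sec:echo}, and the approximate solution is constructed in
Section~\ref{sec:approx}. Section~\ref{sec:error} proves the error estimate and
Corollary~\ref{cor:threshold}.

\section{The approximate solution and the error estimate}\label{sec:reduction}

\subsection{Notations and choice of the parameters}

The horizontal measure is $\dd x/(2\pi)$, and $\av F$ is the horizontal mean of $F$. A norm of a
quantity carrying the index $\pm$ means the sum over both signs, unless the sign is fixed by the
context.

From now on we work with a rescaled problem. Fix integers $N\ge3$ and $A\ge100$. Constants
depend only on $N$ and $A$, and $\beta>0$ is assumed large in terms of them. Let
\begin{equation}\label{eq:range}
\beta^{100}\le T\le\beta^A,\qquad\beta^{-A}\le\nu\le\beta^{-4}T^{-3},
\end{equation}
and set
\begin{equation}\label{eq:param}
\begin{gathered}
R=\beta^{1/30},\qquad\eps=(R\beta/T)^{1/2},\qquad M=\lfloor\beta^{2/5}/\eps\rfloor,
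\qquad t_0=T^{2/5},\qquad L=\log T,\\
K=30A(N+3),\qquad\sigma=\beta^{-4}R^{-K}T^{-1},\\
k_j=2K-j,\qquad t_j=T/k_j,\qquad\vartheta_j=\eps T\sigma R^{j-1}\qquad(1\le j\le K).
\end{gathered}
\end{equation}
Then $L$ is smaller than any fixed positive power of $\beta$, and
\[
\frac{\eps^2}\beta=\frac RT,\qquad t_0\le\eps^{-1}\le M\le T^{1/2},\qquad
\eps t_0\le\beta^{-5},\qquad\sigma\le T^{-N-4}.
\]

Let $Z^\pm=U\pm B$ and $B=\beta(\p_y\psi,-\p_x\psi)$. We write \eqref{eq:MHD} as
\begin{equation}\label{eq:elsasser}
\p_tZ^\pm+Z^\mp\cdot\nabla Z^\pm+\nabla P-\nu\Delta Z^\pm=0,\qquad
\p_t\psi+Z^\pm\cdot\nabla\psi-\nu\Delta\psi=0.
\end{equation}

\subsection{The two main propositions}

\begin{proposition}[Approximate solution]\label{prop:approx}
There are smooth real functions $Z_\ap^\pm=(y\pm\beta,0)+E^\pm$, $\psi_\ap$ and $P_\ap$ on
$[0,t_K]\times\T\times\R$ with the following properties.
\begin{enumerate}[label=\rm(\roman*),leftmargin=*]
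\item We have $\diver Z_\ap^\pm=0$,
$Z_\ap^+-Z_\ap^-=2\beta(\p_y\psi_\ap,-\p_x\psi_\ap)$ and
$|\nabla(\psi_\ap-y)|\lesssim\eps/\beta$. For each fixed $j$, the $H^j$ norms of $E^\pm$,
$\psi_\ap-y$ and $\nabla P_\ap$ are at most $T^{C_j}$. The residuals $\mathcal R^\pm$ and
$\mathfrak r$ in the two equations \eqref{eq:elsasser} have $H^j$ norms at most $T^{C_j}2^{-M}$.
\item We have $\|E^\pm(0)\|_{H^N}\lesssim\eps$, and $|\nabla E^\pm|\le1$ for $0\le t\le t_0$.
\item Let $\p_\parallel=\p_x-(\p_x\psi_\ap/\p_y\psi_\ap)\p_y$ and
$\Sigma^\pm=\p_yZ_\ap^\pm/\p_y\psi_\ap$. There is $\omega(t)\ge0$ with
$\int_{t_0}^{t_K}\omega\dd t\lesssim\beta^{-3}$ such that, for $t_0\le t\le t_K$,
\begin{align*}
|E^+|+|\p_\parallel Z_\ap^+|+T^{-1}|\nabla E^+|+T^{-2}|\nabla\Sigma^\pm|&\lesssim\eps,\\
|E^-|+|\p_\parallel Z_\ap^-|+T^{-1}|\nabla E^-|+|E^{+,2}|+|\p_yP_\ap|&\lesssim\omega,\\
|\nabla E^{\pm,2}|&\lesssim\eps+\eps T\omega.
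\end{align*}
\item Let $u=(E^++E^-)/2$ and $b=(E^+-E^-)/2$. Both $\|u^2(t_K)\|_{L^2}$ and
$\|b^2(t_K)\|_{L^2}$ are at least $c\eps\beta^{-5}$. For some $1\le j\le K$ and for both signs,
$\sup_y(\pm\p_yu_0^1(t_j,y))\ge c\eps^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Error estimate]\label{prop:error}
The solution of \eqref{eq:MHD} with $Z^\pm(0)=Z_\ap^\pm(0)$ exists on $[0,t_K]$ and satisfies
$\|Z^\pm(t)-Z_\ap^\pm(t)\|_{H^3}\le2^{-M/3}$ there.
\end{proposition}

Proposition~\ref{prop:approx} is proved in Sections~\ref{sec:equations}--\ref{sec:approx}, and
Proposition~\ref{prop:error} in Section~\ref{sec:error}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call the parameters of the theorem $\nu_0$ and $\beta_0$. We may assume $N\ge3$ and, replacing
$B$ by $-B$, that $\beta_0>0$. For a small constant $c_0>0$, set
\[
k_0=\lceil\nu_0^{-c_0}\rceil,\qquad\beta=k_0\beta_0,\qquad\nu=k_0^2\nu_0,\qquad
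T=\nu_0^{-2\gamma}\beta^{2N+31/30}.
\]
Then $\eps=\nu_0^\gamma\beta^{-N}$ and $\nu T^3\beta^4\lesssim\nu_0^{1-6\gamma}\beta^{6N+10}$.
Since $0<\gamma<1/6$, we can fix $c_0$ small and then $A$ large so that \eqref{eq:range} holds
for all small $\nu_0$.

Let $(U,B)$ be the solution in Proposition~\ref{prop:error}. Then
$k_0^{-1}(U,B)(t,k_0x,k_0y)$ solves \eqref{eq:MHD} with coefficient $\nu_0$, and is a
perturbation of $((y,0),(\beta_0,0))$. This scaling preserves the range of $\p_yu_0^1$. It
multiplies $L^2$ norms by $k_0^{-3/2}$ and $H^N$ norms by at most $k_0^{N-3/2}$. Hence (ii)
gives \eqref{eq:data}. By (iv) and Proposition~\ref{prop:error}, we obtain
\eqref{eq:reversal} at $t'=t_j$, since $c\eps^{-1}=c\beta^N\nu_0^{-\gamma}$. At $t''=t_K$, the
two norms in \eqref{eq:echo} are at least $c\nu_0^\gamma\beta^{-N-7}$. Finally,
$T/(2K)\le t'\le t''=T/K$. The remaining assertions follow if $c_0$ is small in terms of $N$ and
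$\delta$.
\end{proof}

\section{Derivation of the equations along the field lines}\label{sec:equations}

\subsection{The flux coordinate}

We take $s=\psi(t,x,y)$ as the vertical coordinate and write
\[
y=s+Y(t,x,s),\qquad h=1+\p_sY,\qquad\ell=\p_xY,\qquad
Z^\pm=(s\pm\beta,0)+W^\pm,\qquad W^\pm=(z^\pm,v^\pm).
\]
In Sections~\ref{sec:equations}--\ref{sec:approx}, the symbols $\p_x$, $\diver$ and $\Delta$
refer to the variables $(x,s)$. The Eulerian derivatives are $\p_x-\ell h^{-1}\p_s$ and
$h^{-1}\p_s$. In particular $B=\beta(1,\ell)/h$, that is,
\begin{equation}\label{eq:hl}
h(W^+-W^-)=2\beta(1-h,\ell).
\end{equation}
Let $W=(W^+,W^-)$, $(z,v)=(W^++W^-)/2$ and $J^\pm=v^\pm-\ell z^\pm$. Set also
\begin{gather*}
D_t=\p_t+s\p_x,\qquad\cL=\p_x^2-2\ell h^{-1}\p_x\p_s+(1+\ell^2)h^{-2}\p_s^2,\\
\cP=(\p_xP,\p_sP),\qquad\mathcal G=(\cP^1-\ell h^{-1}\cP^2,\ h^{-1}\cP^2).
\end{gather*}
Thus $\mathcal G$ is the Eulerian gradient of $P$.

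\begin{lemma}\label{lem:flux}
Solutions of \eqref{eq:elsasser} satisfy
\begin{gather}
D_tW^\pm+(z^\mp\mp\beta)\p_xW^\pm+\mathcal G=\nu\cL W^\pm,\qquad
D_tY+z\ell-v=\nu\cL Y,\label{eq:W}\\
\p_x(hz^\pm)+\p_sJ^\pm=\ell,\label{eq:div}\\
\diver(\cP+\mathcal A\cP+\mathcal S)=-2\p_xv,\label{eq:pressure}
\end{gather}
where
\[
\mathcal A=\begin{pmatrix}h-1&-\ell\\-\ell&(1+\ell^2)h^{-1}-1\end{pmatrix},\qquad
\mathcal S=\sum_\pm z^\pm(-\p_sJ^\mp,\p_xJ^\mp)+z^+z^-(-\p_xh,\p_x\ell).
\]
\end{lemma}

\begin{proof}
Both operators $\p_t+Z^\pm\cdot\nabla-\nu\Delta$ annihilate $\psi$. By the chain rule they become
$D_t+(z^\pm\pm\beta)\p_x-\nu\cL$, with no first order derivative in $s$. Applying them to $Z^\mp$,
and their average to $y=s+Y$, gives \eqref{eq:W}. The Eulerian divergence of a field $Z$ is
$h^{-1}[\p_x(hZ^1)+\p_s(Z^2-\ell Z^1)]$, and \eqref{eq:div} follows from $\p_xh=\p_s\ell$.

Let $\{F,G\}=\p_xF\p_sG-\p_sF\p_xG=\diver(G(-\p_sF,\p_xF))$. The Eulerian Jacobian is $h^{-1}$
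times this bracket. Hence the divergence of the first equation in \eqref{eq:elsasser} reads
\[
-\diver(\cP+\mathcal A\cP)=\{v^-,s+z^+\}+\{v^+,s+z^-\}
=2\p_xv+\{J^-,z^+\}+\{J^+,z^-\}+\{\ell,z^+z^-\},
\]
which is \eqref{eq:pressure}.
\end{proof}

\subsection{The label on a field line}

Define
\[
g=h/\av h,\qquad\alpha=\p_x^{-1}(g-1),\qquad\wt F(t,x+\alpha(t,x,s),s)=F(t,x,s).
\]
Since $1+\p_x\alpha=g$, we have $\av{\wt F}=\av{gF}$. The mean flows that matter are
$\zeta^\pm=\av{gz^\pm}$.

\begin{lemma}\label{lem:label}
Let $H=\p_s\cL Y$ and $\Omega=\p_x^{-1}[(H-g\av H)/\av h]$, and set
\[
\cV^\pm=\nu\big[(\cL W^\pm)^{\sim}-\Delta\wt W^\pm-\wt\Omega\,\p_x\wt W^\pm\big].
\]
Then
\begin{align}
(D_t\mp\beta\p_x-\nu\Delta)\wt W^\pm+\zeta^\mp\p_x\wt W^\pm+\wt{\mathcal G}&=\cV^\pm,
\label{eq:Wt}\\
(\p_t-\nu\p_s^2)\zeta^\pm&=\frac1{2\beta}\av{g(W^+-W^-)\cdot\cP}+\av{\cV^{\pm,1}}.
\label{eq:zeta}
\end{align}
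\end{lemma}

\begin{proof}
Differentiate the equation for $Y$ in $s$ and use \eqref{eq:div}. This gives
$D_th+\p_x(hz)=\nu H$, and therefore $D_t\alpha+gz=\av{gz}+\nu\Omega$. By \eqref{eq:hl}, we have
$z^\mp\mp\beta=z\mp\beta/h$. It follows that
\[
D_t\alpha+(z^\mp\mp\beta)g=\av{gz}\mp\beta/\av h+\nu\Omega=\zeta^\mp\mp\beta+\nu\Omega.
\]
The chain rule now turns \eqref{eq:W} into \eqref{eq:Wt}. Take the mean of the first component.
Since $\av{\cP^1}=0$, we have $-\av{h\mathcal G^1}=\av{(1-h,\ell)\cdot\cP}$, and \eqref{eq:hl}
gives \eqref{eq:zeta}.
\end{proof}

\subsection{The formal solution}

We define the profile $\widehat F$ of a function by
\[
F(t,x,s)=\sum_{k\in\Z}\int_\R\widehat F(t,k,\eta)e^{\ii k(x-ts)+\ii\eta s}\dd\eta.
\]
Products become convolutions, and $D_t,\p_x,\p_s$ become $\p_t,\ii k,\ii(\eta-kt)$. For $k\ne0$
we introduce the multipliers
\begin{equation}\label{eq:mult}
r=t-\frac\eta k,\qquad\kappa=(1+r^2)^{-1/2},\qquad e=\kappa\,(r,1),\qquad
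n=\kappa\,(1,-r),\qquad\mu=\frac{\kappa^4}{2\ii\beta k}.
\end{equation}
For $k=0$ we set $\kappa=\mu=0$, $e=(1,0)$ and $n=(0,1)$. In all cases $n$ is parallel to the
wave vector, $e\perp n$, $e^2=n^1=\kappa$ and $\p_te=\kappa^2n$. The Alfv\'en amplitudes are
\[
f^\pm=e\cdot\wt W^\pm.
\]

A function has \emph{order} $m$ if its profile is bounded, smooth in $t$, and supported where
$|k|\le2Km$ and $|\eta-qT|\le m$ for some integer $q$ with $|q|\le m$. A \emph{series} is an
expression $F=\sum_{m=1}^M\tau^mF_m$, where $F_m$ has order $m$ and $\tau$ is a formal variable.
We compute modulo $\tau^{M+1}$. Changes of variables are defined by Taylor's formula, and they
map series to series.

Fix a real even function $\varphi(s)$ with $\widehat\varphi\in C_c^\infty(-1,1)$ and
$\varphi(0)>0$. The wave is
\[
z_*=\eps\varphi(s)\sum_{K\le|k|<2K}e^{\ii k(x-ts+\beta t)},\qquad
W_*=(W_*^+,W_*^-)=(\tau(z_*,0),0).
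\]
Let $G_0=-(2\beta)^{-1}\p_s^{-2}z_*(t_0)$ and $\zeta_0=\tau\sigma\varphi(s)\cos(Ts)$. At the time
$t_0$, we prescribe
\begin{equation}\label{eq:t0data}
Y=\tau\p_sG_0,\qquad W^-=\tau(0,\p_xG_0)+\zeta_0\,(1,\ell)/h,
\end{equation}
and define $W^+$ by \eqref{eq:hl}. Then $hz^-=\zeta_0$ and $J^-=\tau\p_xG_0$, so \eqref{eq:div}
holds for the lower sign. It holds for the upper sign because $B$ is divergence free. Moreover,
$\av Y=0$ and $\zeta^\pm=\zeta_0$ at the time $t_0$.

Transform these data to Eulerian variables and solve \eqref{eq:elsasser} order by order. At each
order, the profiles of $u$ and $\psi-y$ solve linear ordinary differential equations in $t$ with
bounded coefficients, forced by the lower orders. They can be solved forward and backward in
time. Transforming back, we obtain real series $Y,W,\cP$ on $[0,t_K]$ which satisfy
Lemmas~\ref{lem:flux} and \ref{lem:label}.

For each series $F$ depending on $\sigma$, we write
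\[
F=F_\rb+F_\re,\qquad F_\rb=F|_{\sigma=0},
\]
and call $F_\rb$ the background part and $F_\re$ the echo part. Background parts contain only
$q=0$. On the support of a background term of order $m$, we therefore have
\begin{equation}\label{eq:bgkappa}
\kappa\le2m/t,\qquad|\eta-kt|\lesssim m(1+t).
\end{equation}

\section{Estimates for the formal solution}\label{sec:formal}

\subsection{The norms}

Let $I$ be an interval with endpoint $t_0$, contained in $[t_0,t_K]$ or in $[0,t_0]$. Set $T_I=T$
in the first case and $T_I=t_0$ in the second. Let
$\varrho(t)=4\exp(-|t-t_0|/(2T_I))\in[2,4]$. For $a\in\{-1,0,1\}$ and $p\in\{1,\infty\}$, define
\[
\|F\|_{a,p}=\sum_{m=1}^Mm^a
\Big\|\,\|\varrho^m\widehat F_m(\cdot,k,\eta)\|_{L^p(I)}\Big\|_{(L^1\cap L^2)(\Z\times\R)}.
\]
We write $O_{a,p}(c)$ for a series whose norm is $\lesssim c$. Bounded multipliers are bounded
in these norms. Young's inequality and the support conditions give
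\begin{equation}\label{eq:rules}
\begin{gathered}
\|FG\|_{a,p}\le\|F\|_{a,p}\|G\|_{0,\infty}\quad(a\le0),\qquad
\|FG\|_{1,p}\le2\|F\|_{1,p}\|G\|_{1,\infty},\\
\|\p_xF\|_{a-1,p}+T^{-1}\|\p_sF\|_{a-1,p}\lesssim\|F\|_{a,p}\le M\|F\|_{a-1,p},\\
\|\kappa F\|_{a,1}\lesssim L\|F\|_{a,\infty},\qquad\|\kappa^2F\|_{a,1}\le\pi\|F\|_{a,\infty}.
\end{gathered}
\end{equation}
Let $\mathcal D^\pm F$ be the solution of $(D_t\mp\beta\p_x-\nu\Delta)\mathcal D^\pm F=F$ which
vanishes at $t_0$. Then
\begin{equation}\label{eq:duhamel}
\|\mathcal D^\pm F\|_{a,\infty}\lesssim\min\{\|F\|_{a,1},\ T_I\|F\|_{a-1,\infty}\}.
\end{equation}
Indeed, at order $m$ the weight contributes the kernel $e^{-m|t-t'|/(2T_I)}$. Forward in time, the
heat factor is at most one. Backward in time, it is at most
$e^{C\nu T^2m^2|t-t'|}\le e^{m|t-t'|/(4t_0)}$.

\begin{remark}\label{rem:theta}
For $0<\Theta\le1$, the rules \eqref{eq:rules} and \eqref{eq:duhamel} also hold for the norms
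$\|F_\rb\|_{a,p}+\Theta^{-1}\|F_\re\|_{a,p}$. Lemma~\ref{lem:structure} below uses only these
rules, so it holds for these norms too. Suppose that $\|W_\rb\|_{1,\infty}\lesssim\eps$ and
$\|W_\re\|_{1,\infty}\le\eps$, and choose $\Theta=\|W_\re\|_{1,\infty}/\eps$. Then each bound
$\|F\|\lesssim c\eps$ in that lemma, with $\varkappa=1$, yields
$\|F_\re\|\lesssim c\|W_\re\|_{1,\infty}$.
\end{remark}

\subsection{The equations for the amplitudes}

Define
\[
\cP_\lin[W]=-2\kappa nv,\qquad
\mathcal Q(W,W')=\frac1{2\beta}\av{(W^+-W^-)\cdot\cP_\lin[W']}.
\]
By \eqref{eq:rules},
\begin{equation}\label{eq:Q}
\|\mathcal Q(W,W')\|_{0,1}\lesssim\beta^{-1}L\|W\|_{0,\infty}\|v'\|_{0,\infty}.
\end{equation}

\begin{lemma}\label{lem:structure}
Suppose that $\|W\|_{1,\infty}\le C_0\eps$ on $I$. Let $\varkappa\le1$ bound $\kappa$ on the
supports of the series under consideration. With constants depending on $C_0$, we have
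\begin{gather}
\|h-1\|_{1,\infty}+\|\ell\|_{1,\infty}\lesssim\eps/\beta,\qquad
\|v^\pm\|_{1,1}+\beta\|\ell\|_{1,1}\lesssim\eps L,\qquad
\|\av Y\|_{0,\infty}\lesssim\nu T^2\eps/\beta,\label{eq:coef}\\
\|\wt F-F\|_{a,p}\lesssim\eps M\beta^{-1}\|F\|_{a,p},\qquad
\|W^\pm-ef^\pm\|_{1,\infty}\lesssim(1+\eps M)\eps/\beta,\label{eq:comp}\\
\|\cP\|_{0,\infty}\lesssim\eps,\qquad\|\cP\|_{0,1}\lesssim\eps L,\qquad
\|\cV^\pm\|_{-1,\infty}\lesssim\nu T^2\eps^2/\beta.\label{eq:PV}
\end{gather}
Moreover,
\begin{align}
(D_t\mp\beta\p_x-\nu\Delta)f^\pm&=\mu(f^+-f^-)-e\cdot(\zeta^\mp\p_x\wt W^\pm)
+\cE^\pm+e\cdot\cV^\pm,\label{eq:f}\\
(\p_t-\nu\p_s^2)\zeta^\pm&=\mathcal Q(W,W)+\cE_0+\av{\cV^{\pm,1}},\label{eq:zetaQ}
\end{align}
where
\begin{equation}\label{eq:E}
\|\cE^\pm\|_{1,1}\lesssim\eps^2M\beta^{-1}(\varkappa+\eps M)L,\qquad
\|\cE_0\|_{0,1}\lesssim\eps^3\beta^{-1}L.
\end{equation}
The same statements hold if $M$ is replaced throughout by a smaller positive integer.
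\end{lemma}

\begin{proof}
\emph{Step 1. The coefficients and the vertical components.}
By \eqref{eq:hl}, we have $h^{-1}=1+(z^+-z^-)/(2\beta)$ and $\ell=h(v^+-v^-)/(2\beta)$. This gives
the first bound in \eqref{eq:coef}, and $\|\ell\|_{a,p}\lesssim\beta^{-1}\|v^\pm\|_{a,p}$.
Equation \eqref{eq:div} is equivalent to
\begin{equation}\label{eq:normal}
n\cdot W^\pm=\frac\kappa{\ii k}\ell-n\cdot((h-1)z^\pm,-\ell z^\pm),
\end{equation}
where the first term on the right is absent for $k=0$. Since
$v^\pm=\kappa\,e\cdot W^\pm+n^2\,n\cdot W^\pm$, at each order we have
\begin{equation}\label{eq:v}
|\widehat{v^\pm}|\le\kappa\big(|\widehat{W^\pm}|+|\widehat\ell|
+|\widehat{(h-1)z^\pm}|\big)+|\widehat{\ell z^\pm}|.
\end{equation}
The last term is absorbed, and the second bound in \eqref{eq:coef} follows. By \eqref{eq:div},
$\av{J^\pm}=0$. Hence $\p_t\av Y=\nu\av{\cL Y}$. Writing $\cL Y$ in terms of first derivatives of
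$h$ and $\ell$ gives $\|\cL Y\|_{0,\infty}\lesssim T\eps/\beta$, which proves the third bound.

\emph{Step 2. The change of label.}
The inverse of $x\mapsto x+\alpha$ is $x\mapsto x+\xi$, where $\xi=-\wt\alpha$ and
$\wt F=\sum_{j\ge0}\xi^j\p_x^jF/j!$. We have
\[
\|\xi^j\p_x^jF\|_{a,p}\le(CM\|\xi\|_{1,\infty})^j\|F\|_{a,p},\qquad
\|\alpha\|_{1,\infty}\lesssim\eps/\beta,\qquad\eps M/\beta\le\beta^{-3/5}.
\]
The iteration $\xi\mapsto-\sum_j\xi^j\p_x^j\alpha/j!$ thus preserves the ball
$\|\xi\|_{1,\infty}\le2\|\alpha\|_{1,\infty}$, and it is stationary after $M$ steps. This proves
the first bound in \eqref{eq:comp}.

By \eqref{eq:normal}, $n\cdot(W^+-W^-)=O_{1,\infty}(\eps^2/\beta)$. Hence
$2\beta\ell=\kappa\,e\cdot(W^+-W^-)+O_{1,\infty}(\eps^2/\beta)$. Inserting this in
\eqref{eq:normal} and changing the label, we get
\begin{equation}\label{eq:normal2}
n\cdot\wt W^\pm=\frac{\kappa^2}{2\ii\beta k}(f^+-f^-)+O_{1,\infty}(\eps^2M/\beta).
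\end{equation}
The second bound in \eqref{eq:comp} follows.

\emph{Step 3. The pressure.}
Since $\cP$ is a gradient, \eqref{eq:pressure} becomes
\[
\cP=\cP_\lin[W]-n\,\big(n\cdot(\mathcal A\cP+\mathcal S)\big).
\]
Use \eqref{eq:div} to replace $\p_sJ^\mp$ in $\mathcal S^1$ by $\ell-\p_x(hz^\mp)$. Then
\eqref{eq:coef} gives $\|\mathcal S\|_{0,\infty}\lesssim\eps^2$ and
$\|\mathcal S^2\|_{0,1}\lesssim\eps^2L$. The component $\mathcal S^1$ is multiplied by
$n^1=\kappa$, and $\mathcal A\cP$ is absorbed. We obtain the bounds for $\cP$ in \eqref{eq:PV},
together with
\begin{equation}\label{eq:P}
\|\cP-\cP_\lin[W]\|_{0,1}\lesssim\eps^2L,\qquad
\|\cP\|_{1,1}\lesssim(\varkappa+\eps M)\eps L.
\end{equation}
Now \eqref{eq:zeta} gives \eqref{eq:zetaQ} and the bound for $\cE_0$.

Apply $e$ to \eqref{eq:Wt}, and use $\p_te=\kappa^2n$ and $e\cdot\cP=0$. We obtain \eqref{eq:f}
with
\[
\cE^\pm=\big[\kappa^2n\cdot\wt W^\pm-\mu(f^+-f^-)\big]-e\cdot(\wt{\mathcal G}-\cP).
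\]
The bracket is $O_{1,1}(\varkappa L\eps^2M/\beta)$ by \eqref{eq:normal2}. By \eqref{eq:coef} and
\eqref{eq:comp}, the last term is $O_{1,1}(\eps M\beta^{-1}\|\cP\|_{1,1})$. Thus \eqref{eq:E}
follows from \eqref{eq:P}.

\emph{Step 4. The diffusion terms.}
By \eqref{eq:rules}, $\|\Omega\|_{-1,\infty}\lesssim T^2\eps/\beta$ and
$\|(\cL-\Delta)W^\pm\|_{-1,\infty}\lesssim T^2\eps^2/\beta$. It remains to estimate
\[
(\Delta W^\pm)^{\sim}-\Delta\wt W^\pm=\sum_{j\ge1}\frac1{j!}[\xi^j,\Delta]\p_x^jW^\pm.
\]
If $\xi^j$ contributes the order $m_1$ and $W^\pm$ the order $m_2$, then the symbol of the
commutator is at most $CT^2m_1(m_1+m_2)$. The $j$th term therefore has $\|\cdot\|_{-1,\infty}$
norm at most $T^2(C\eps/\beta)^jM^{j-1}\eps$. Summation completes the proof of \eqref{eq:PV}.
\end{proof}

We have $(\eps M)^2/\beta\le\beta^{-1/5}$, while $R^{-5}=\beta^{-1/6}$. Apply
\eqref{eq:duhamel} to \eqref{eq:f}, and use $\|\cV\|_{0,\infty}\le M\|\cV\|_{-1,\infty}$. For
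large $\beta$, we obtain
\begin{equation}\label{eq:fduhamel}
f^\pm=f^\pm_{\rm free}-\mathcal D^\pm\big[e\cdot(\zeta^\mp\p_x\wt W^\pm)\big]
+O_{1,\infty}(R^{-5}\eps),\qquad W^\pm=ef^\pm+O_{1,\infty}(R^{-5}\eps),
\end{equation}
with constants independent of $C_0$. Here $f^\pm_{\rm free}$ is the solution of
$(D_t\mp\beta\p_x-\nu\Delta)f=0$ with the value $f^\pm(t_0)$ at $t_0$. The term containing
$\mathcal D^\pm$ is $O_{1,\infty}(T_I\|\zeta\|_{0,\infty}\|W\|_{1,\infty})$.
Remark~\ref{rem:theta} applies to \eqref{eq:fduhamel} as well.

\subsection{The background and the initial interval}

\begin{lemma}\label{lem:background}
On $[t_0,t_K]$, we have
\begin{equation}\label{eq:background}
\|W_\rb-W_*\|_{1,\infty}\lesssim R^{-5}\eps,\qquad
\|\zeta_\rb^\pm\|_{0,\infty}\lesssim R\beta^{-4}T^{-1}.
\end{equation}
With the norm restricted to times larger than $t\ge t_0$, we have
$\|v^\pm_\rb\|_{0,\infty}\lesssim\eps/t$. On $[0,t_0]$, we have
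$\|W_\rb\|_{1,\infty}\lesssim\eps$ and $\|W_\re\|_{1,\infty}\lesssim\sigma$.
\end{lemma}

\begin{proof}
The norms depend continuously on $I$, so we may use a bootstrap. Let $\sigma=0$, and assume
$\|W\|_{1,\infty}\le C_0\eps$ on $[t_0,t_*]$. The bound for $v^\pm$ follows from \eqref{eq:v} and
\eqref{eq:bgkappa}. Since $\zeta^\pm(t_0)=0$, equations \eqref{eq:zetaQ} and \eqref{eq:Q} give
\[
\|\zeta^\pm\|_{0,\infty}\lesssim\frac{\eps^2}\beta\Big(\frac L{t_0}+\eps L+\nu T^3\Big)
\lesssim\frac RT\beta^{-4}.
\]
By \eqref{eq:t0data}, $W(t_0)$ differs from $W_*(t_0)$ by $O(\eps/t_0+\eps^2)$. On the support of
$z_*$, we have $e=(1,0)+O(1/t_0)$ and the heat factor is $1+O(\nu T^3)$. Hence
\eqref{eq:fduhamel} gives the first bound in \eqref{eq:background}. This improves the assumption
when $C_0$ is large.

On $[0,t_0]$, we only use $\|\zeta\|_{0,\infty}\lesssim\|W\|_{1,\infty}$ and
$\eps t_0\le\beta^{-5}$. The same bootstrap gives $\|W_\rb\|_{1,\infty}\lesssim\eps$. As long as
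$\|W_\re\|_{1,\infty}\le\eps$, Remark~\ref{rem:theta} gives
$\|W_\re\|_{1,\infty}\lesssim\sigma+R^{-5}\|W_\re\|_{1,\infty}$. This proves the last assertion.
\end{proof}

\section{The echo chain}\label{sec:echo}

Let $c_0=1$ and $c_j=c_{j-1}k_j(t_j-t_{j-1})/T$, so that $c_j\approx1$. Define
\[
\zeta_j=c_j\sigma R^j(\tau\varphi(s))^{2j+1}\cos(Ts-j\pi/2),\qquad
\chi_j=(1-k_j^{-2}\p_s^2)^{-1/2}\varphi^{2j}.
\]
Each $\chi_j$ is a Schwartz function. It is positive, because the Bessel kernel is positive.

\begin{proposition}\label{prop:chain}
On $[t_0,t_K]$, we have
\begin{equation}\label{eq:chainbound}
\|W_\re\|_{1,\infty}\lesssim\eps\beta^{-4},\qquad
\|\zeta_\re^\pm\|_{0,\infty}\lesssim\beta^{-4}T^{-1}.
\end{equation}
For $1\le j\le K$, there is a phase $\phi_j$ such that, at the time $t_j$,
\begin{equation}\label{eq:chain}
v_\re^+=c_j\vartheta_j\tau^{2j}\chi_j(s)\cos(k_jx+\phi_j)+O_{0,\infty}(\vartheta_j/R),\qquad
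v_\re^-=O_{0,\infty}(\vartheta_j/R).
\end{equation}
\end{proposition}

\begin{proof}
Let $\cN_1(t)=\|W_\re\|_{1,\infty}$ and $\cN_0(t)=\|\zeta_\re^\pm\|_{0,\infty}$, with norms taken on
$[t_0,t]$. Note that $\cN_0\gtrsim\sigma$. We argue under the bootstrap assumptions
$\cN_1\le\eps\beta^{-3}$ and $\cN_0\le\beta^{-3}/T$, and we write $\zeta=\zeta_\re^-$.

\emph{Step 1. A closed equation for the mean flow.}
The echo part of $\zeta^\mp\p_x\wt W^\pm$ is
$\zeta^\mp_\re\p_x\wt W^\pm_\rb+\zeta^\mp\p_x\wt W^\pm_\re$. Hence \eqref{eq:fduhamel},
Remark~\ref{rem:theta} and \eqref{eq:background} give
$\cN_1\lesssim\sigma+\eps T\cN_0+R^{-5}\cN_1$. It follows that
\begin{equation}\label{eq:N1}
\cN_1\lesssim\eps T\cN_0.
\end{equation}
The same estimates show that, up to terms $O_{1,\infty}(R^{-5}\eps T\cN_0)$,
\begin{equation}\label{eq:fe}
f_\re^+=-\tau\mathcal D^+[e^1(\zeta\,\p_xz_*)],\qquad f_\re^-=0,\qquad
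v_\re^\pm=\kappa f_\re^\pm.
\end{equation}

The echo part of $\mathcal Q(W,W)$ is
\[
\mathcal Q(W_*,W_\re)+\mathcal Q(W_\rb-W_*,W_\re)+\mathcal Q(W_\re,W_\rb)
+\mathcal Q(W_\re,W_\re).
\]
By \eqref{eq:Q} and Lemma~\ref{lem:background}, the last three terms are
$O_{0,1}(R^{-5}L\eps\cN_1/\beta)$. The echo parts of $\cE_0$ and $\av{\cV^{\pm,1}}$ contribute no
more than this to $\zeta_\re^\pm$. By \eqref{eq:N1}, these errors are at most
$CR^{-4}L\cN_0\le R^{-3}\cN_0$. The first term is $-\tau\beta^{-1}\av{z_*\kappa^2v_\re}$, and we
insert \eqref{eq:fe} in it. The free evolution of $\zeta_0$ is $\zeta_0+O(\nu T^3\sigma)$. We
conclude that
\begin{equation}\label{eq:volterra}
\zeta_\re^\pm=\zeta_0+\cK\zeta+O_{0,\infty}(R^{-3}\cN_0),
\end{equation}
where
\begin{equation}\label{eq:K}
\widehat{\cK\zeta}(t)=\frac{\tau^2R}{2T}\sum_{K\le|k|<2K}\ii k\int_{t_0}^t\widehat\varphi*
\bigg[\kappa^3(t',k,\cdot)\int_{t_0}^{t'}e^1(t'',k,\cdot)\,
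(\widehat\varphi*\widehat\zeta)(t'')\dd t''\bigg]\dd t'.
\end{equation}
In \eqref{eq:K} we have suppressed two heat factors. They lie in $[0,1]$, and they equal
$1+O(\nu T^3)$ on terms of order at most $2K+1$.

\emph{Step 2. Localization in time.}
Let $w=T^{3/4}$. The function in square brackets in \eqref{eq:K} is supported where
$|\eta-qT|\le M\le T^{1/2}$ for some integer $q$. The inner integral is bounded by $t'$ times the
supremum in time of $|\widehat\varphi*\widehat\zeta|$. There are three cases.

If $q=0$, then $\int\kappa^3t'\dd t'\lesssim M$.

If $q\ne0$ and $(k,q)$ is not one of the pairs $\pm(k_j,1)$, then $qT/k$ is either negative or at
least $2T/(2K-1)$. Its distance from $[0,t_K]$ is comparable to $T$ or larger, and
$\int\kappa^3t'\dd t'\lesssim1$.

If $(k,q)=\pm(k_j,1)$, then the times $|t'-t_j|\ge w$ contribute
$\int\kappa^3t'\dd t'\lesssim Tw^{-2}$. For $|t'-t_j|\le w$, we replace the upper limit of the
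inner integral by $t_j-w$, with an error of relative size $w/T$. Denote the resulting part of
\eqref{eq:K} by $\cK_j\zeta$.

Since $Rw/T\le R^{-3}$, we obtain
\begin{equation}\label{eq:volterra2}
\zeta_\re^\pm=\zeta_0+\sum_{j=1}^K\cK_j\zeta+O_{0,\infty}(R^{-3}\cN_0).
\end{equation}
The term $\cK_j\zeta$ vanishes for $t\le t_j-w$, and its norm is at most $CR\,\cN_0(t_j-w)$. By
induction on $j$, \eqref{eq:volterra2} gives
\begin{equation}\label{eq:N0}
\cN_0(t_j-w)\lesssim\sigma R^{j-1},\qquad\cN_0(t_j)\lesssim\sigma R^j.
\end{equation}
Since $\sigma R^K=\beta^{-4}/T$, this and \eqref{eq:N1} improve the bootstrap assumptions and
prove \eqref{eq:chainbound}.

\emph{Step 3. The leading term.}
We claim that, for $0\le j<K$,
\begin{equation}\label{eq:induction}
\zeta=\zeta_j+O_{0,\infty}(\sigma R^{j-1})\qquad\text{on }[t_j+w,t_{j+1}-w].
\end{equation}
For $j=0$ this is \eqref{eq:volterra2}. Let $j\ge1$. By \eqref{eq:N0}, every term in
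\eqref{eq:volterra2} other than $\cK_j\zeta$ is $O(\sigma R^{j-1})$ on this interval. By
\eqref{eq:N0} and the induction hypothesis, we may replace $\zeta$ in $\cK_j\zeta$ by
$\zeta_{j-1}\mathbf 1_{[t_{j-1},t_j]}$, with the same error. In $\cK_j$ we have
\[
e^1=-1+O(w^{-2}),\qquad\int_{t_j-w}^{t_j+w}\kappa^3\dd t'=2+O(w^{-2}).
\]
Therefore, up to a relative error $O(1/R)$, the operator $\cK_j$ multiplies the harmonics
$e^{\pm\ii Ts}$ of $\zeta_{j-1}$ by
\[
\mp\ii\,\tau^2\varphi^2R\,k_j(t_j-t_{j-1})/T.
\]
The result is $\zeta_j$, and \eqref{eq:induction} follows.

Finally, we evaluate \eqref{eq:fe} at $t_j$. By \eqref{eq:N0}, its errors are
$O(R^{-4}\vartheta_j)$. By \eqref{eq:N0} and \eqref{eq:induction}, we may replace $\zeta$ by
$\zeta_{j-1}\mathbf 1_{[t_{j-1},t_j-w]}$, with an error $O(\vartheta_j/R)$. On the resulting
support, $\kappa(t_j)\lesssim1/T$ unless $(k,q)=\pm(k_j,1)$. The component of $f_\re^+(t_j)$ with
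$(k,q)=(k_j,1)$ equals
\[
\tfrac12c_j\vartheta_j(\tau\varphi)^{2j}\,\ii(-\ii)^{j-1}e^{\ii\beta T}e^{\ii k_jx}
+O(\vartheta_j/R),
\]
because $e^{\ii k_j(x-t_js)}e^{\ii Ts}=e^{\ii k_jx}$. On this component, $\kappa$ acts as
$(1-k_j^{-2}\p_s^2)^{-1/2}$. Adding the complex conjugate proves \eqref{eq:chain}.
\end{proof}

\section{Construction of the approximate solution}\label{sec:approx}

\subsection{The counter-propagating wave}

For the error estimate, we need $W^-$ to be small in $L^1$ in time. The reason for this smallness
is that a strong field reflects very little of a wave at its critical time.

\begin{lemma}\label{lem:reflection}
Let $M_0=\lceil L^2\rceil$. If the norms are truncated at the order $M_0$, then
$\|W^-\|_{0,1}\lesssim\beta^{-3}$ on $[t_0,t_K]$.
\end{lemma}

\begin{proof}
For $k\ne0$, define $\varsigma_0=0$ and
\[
\varsigma_{j+1}=\frac{\mu(1-\varsigma_j)^2-\p_t\varsigma_j}{2\ii\beta k}.
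\]
By induction, $\varsigma_{j+1}-\varsigma_j$ and each of its time derivatives are
$O_j((\beta|k|)^{-j-2}\kappa^4)$. Let $\varsigma=\varsigma_A$, and let $\varsigma=0$ for $k=0$.
Since $T\le\beta^A$, we have $|\varsigma|\lesssim\kappa^4$ and
\[
\mu(1-\varsigma)^2-\p_t\varsigma-2\ii\beta k\varsigma=O(T^{-1}\kappa^4).
\]
Let $\mathcal J^\pm$ be the sum of the last three terms in \eqref{eq:f}. Then
$F=f^--\varsigma f^+$ satisfies
\[
(D_t+\beta\p_x-\nu\Delta+\mu(1-\varsigma))F=O(T^{-1}\kappa^4)f^++\mathcal J^-
-\varsigma\mathcal J^+.
\]
The propagator of the left side is bounded, since $\int|\mu|\dd t\lesssim1$.

We apply Lemma~\ref{lem:structure} with $M_0$ in place of $M$. For the background part we take
$\varkappa=2M_0/t_0$, which is allowed by \eqref{eq:bgkappa}. For the echo part we use
Remark~\ref{rem:theta} and \eqref{eq:chainbound}. This gives
\[
\|\cE^\pm\|_{0,1}+\|\cV^\pm\|_{0,1}\lesssim RL^3\beta^{-4}/T.
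\]
Since $\|\zeta^\pm\|_{0,\infty}\lesssim R\beta^{-4}/T$, the transport terms in $\mathcal J^-$ and
$\varsigma\mathcal J^+$ have $\|\cdot\|_{0,1}$ norms at most
\[
CR\beta^{-4}T^{-1}(M_0\|W^-\|_{0,1}+\eps).
\]
By \eqref{eq:t0data} and \eqref{eq:bgkappa}, the norm of $F(t_0)$ is at most
$C(\eps t_0^{-2}+\sigma)\le\beta^{-4}/T$. Altogether,
\[
T\|F\|_{0,\infty}\lesssim RL^3\beta^{-4}(1+\|W^-\|_{0,1}).
\]
On the other hand, $\wt z^-=e^1(F+\varsigma f^+)+\kappa\,n\cdot\wt W^-$. Together with
\eqref{eq:coef} and \eqref{eq:comp}, this implies
$\|W^-\|_{0,1}\lesssim T\|F\|_{0,\infty}+\eps L$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:approx}}

\emph{Step 1. Definition and residuals.}
Let $\Phi=(hz,v-\ell z)$. By \eqref{eq:div}, the series satisfy the linear relation
$\diver\Phi=\p_xY$. We regard $Y$, $\Phi$ and $\cP$ as polynomials of degree $M$ in a complex
variable $\tau$, with $|\tau|\le2$. From these polynomials we define the functions $h$ and $\ell$,
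then $z=\Phi^1/h$ and $v=\Phi^2+\ell z$, and then $W^\pm$ by \eqref{eq:hl}. The identities
\eqref{eq:hl} and \eqref{eq:div} now hold exactly, and $\cP$ is a gradient.

Since $\varrho\ge2$, the estimates of Sections~\ref{sec:formal} and \ref{sec:echo} give
$|h-1|+|\ell|\lesssim\eps/\beta$. They also bound every fixed Sobolev norm of $Y$, $\Phi$ and $\cP$
by $T^C$. The same is true for $D_tY$ and $D_t\Phi$, by the formal equations \eqref{eq:W}.
Consider the residuals of \eqref{eq:W}, and the difference between the new $W^\pm$ and its Taylor
polynomial of degree $M$. These are holomorphic in $\tau$, bounded by $T^C$ in each fixed Sobolev
norm, and divisible by $\tau^{M+1}$. By the Schwarz lemma, they are at most $T^C2^{-M}$ at
$\tau=1$.

We now set $\tau=1$. Define $\psi_\ap$ by inverting $y=s+Y$, and let
$Z_\ap^\pm=(s\pm\beta,0)+W^\pm$, so that $E^\pm=W^\pm-(Y,0)$. Let $P_\ap$ be a potential of $\cP$.
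By the chain rule, $-h\mathfrak r$ is the residual of the equation for $Y$, and $\mathcal R^\pm$ is
the residual of the equation for $W^\pm$ plus $\mathfrak r\,\p_sZ_\ap^\pm$. This proves (i).

\emph{Step 2. The upper bounds.}
At $\tau=1$, the factor $\varrho^{-m}\le2^{-m}$ absorbs any fixed power of $m$. Thus $\p_x$ costs a
constant, and $\p_s$ costs at most $CT$. On background parts, $\p_s$ costs only $C(1+t)$. By
Lemma~\ref{lem:background}, the derivatives of $W$ and $Y$ up to order $N+1$ at $t=0$ are
$O(\eps+\sigma T^{N+1})=O(\eps)$ in $L^2\cap L^\infty$. The first derivatives on $[0,t_0]$ are
$O(\eps t_0+\sigma T)$. This proves (ii).

For $t\ge t_0$, let $\omega(t)$ be the sum of the $L^\infty$ norms of $W^-$, $v^+$, $Y$, $\cP$ and
of their images under $\p_x$ and $T^{-1}\p_s$. The orders $m>M_0$ contribute less than any fixed
power of $1/T$. By Lemma~\ref{lem:reflection}, \eqref{eq:coef} and \eqref{eq:PV}, the remaining
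orders give $\int\omega\dd t\lesssim\beta^{-3}$. The first two lines of (iii) follow, since
$\p_\parallel Z_\ap^\pm=\p_xW^\pm$ and $\Sigma^\pm=e_1+\p_sW^\pm$. For the third, incompressibility
bounds the Eulerian gradient of $E^{\pm,2}$ by
\[
|(\p_x-\ell h^{-1}\p_s)E^\pm|\lesssim\eps+|\ell|\,\eps T\lesssim\eps+\eps T\omega.
\]

\emph{Step 3. The lower bounds.}
At the times $t_j$, we have $v_\rb^\pm=O(\eps/T)$ in $L^2\cap L^\infty$. Since
$\vartheta_K=\eps\beta^{-4}/R$, the first assertion of (iv) follows from \eqref{eq:chain} with
$j=K$.

We have $T\vartheta_1<1<T\vartheta_K$, so we can choose $j$ with $R^{-1}<T\vartheta_j\le1$. At the
time $t_j$, equations \eqref{eq:hl}, \eqref{eq:chain} and \eqref{eq:coef} give
\[
Y=\frac{c_j\vartheta_j}{2\beta k_j}\chi_j(s)\sin(k_jx+\phi_j)
+O\Big(\frac{\vartheta_j}{\beta R}\Big),\qquad hz=\frac12z_*+O(R^{-5}\eps)
\]
in $L^\infty$. Fix a nonzero $\Psi\in C_c^\infty(\R)$ with $\Psi\ge0$, supported where
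$\varphi>0$. Changing variables and expanding $e^{-\ii TY}$, we obtain
\begin{align*}
\mathcal I:=\int u_0^1(t_j,y)\Psi(y)e^{-\ii Ty}\dd y
&=\int\av{h(z-Y)\Psi(s+Y)e^{-\ii TY}}e^{-\ii Ts}\dd s\\
&=\int\big(\av{hz}-\ii T\av{hzY}\big)\Psi(s)e^{-\ii Ts}\dd s
+O\big(\|Y\|_\infty+\eps T^2\|Y\|_\infty^2\big).
\end{align*}
Here $\av{hz}=\av h(\zeta^++\zeta^-)/2=O(1/T)$. For some phase $\phi$, we have
\[
\av{hzY}=\frac{c_j\eps\vartheta_j}{4\beta k_j}\varphi\chi_j\sin(Ts+\phi)
+O\Big(\frac{\eps\vartheta_j}{\beta R}\Big).
\]
Since $\int\varphi\chi_j\Psi\dd s>0$ and $T\|Y\|_\infty\lesssim1/\beta$, this term dominates, and
\[
T|\mathcal I|\gtrsim\frac{\eps T^2\vartheta_j}\beta\ge\frac{\eps T}{R\beta}=\frac1\eps.
\]
Integrate by parts and use $|u_0^1|\lesssim\eps$. For a suitable phase $\phi'$, we obtain
\[
\int\p_yu_0^1(t_j,y)\,\Psi(y)\big(1\pm\cos(Ty+\phi')\big)\dd y=\pm T|\mathcal I|+O(\eps).
\]
Both test functions are nonnegative and have bounded integrals. This proves (iv).\qed

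\section{Proof of the error estimate}\label{sec:error}

In this section all derivatives are Eulerian, and $\|\cdot\|$ is the $L^2$ norm. We drop the
subscript $\ap$, and write the exact solution as $Z^\pm+w^\pm$, $\psi+\phi$, $P+p$. Its flux
function is the solution of the second equation in \eqref{eq:elsasser} with $\phi(0)=0$. With
$\cT_\pm=\p_t+Z^\pm\cdot\nabla-\nu\Delta$, we have
\begin{equation}\label{eq:w}
\cT_\mp w^\pm+w^\mp\cdot\nabla Z^\pm+\nabla p=F^\pm,\qquad
\cT_\pm\phi+w^\pm\cdot\nabla\psi=G,\qquad w^+-w^-=2\beta(\p_y\phi,-\p_x\phi),
\end{equation}
where $F^\pm=-w^\mp\cdot\nabla w^\pm-\mathcal R^\pm$ and $G=-w^+\cdot\nabla\phi-\mathfrak r$. Set
\[
\cN(t)=\sup_{[0,t]}(\|w^\pm\|+\|\phi\|),\qquad
\mathcal F(t)=\sup_{[0,t]}(\|F^\pm\|+\|G\|)+2^{-M}\cN(t).
\]

\subsection{The linear estimate}

\begin{lemma}\label{lem:linear}
As long as the solution exists and $t\le t_K$, we have
$\cN(t)\le\exp(C\beta^{11/30}/\eps)\mathcal F(t)$.
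\end{lemma}

\begin{proof}
On $[0,t_0]$, the gradients of $Z^\pm$ and $\psi$ are bounded. The $L^2$ energy estimate for
\eqref{eq:w} gives $\cN\le e^{Ct_0}\mathcal F\le e^{C/\eps}\mathcal F$. From now on, $t\ge t_0$.

\emph{Step 1. The good unknown.}
Define
\[
d=-\phi/\p_y\psi,\qquad\Gamma^\pm=w^\pm+d\,\p_yZ^\pm.
\]
The triple $(\p_yZ^\pm,\p_y\psi,\p_yP)$ solves the first two equations in \eqref{eq:w}, with
right sides $\p_y\mathcal R^\pm$ and $\p_y\mathfrak r$. Substitution therefore gives
\begin{align}
\p_y\psi\,\cT_\mp d&=\Gamma^\mp\cdot\nabla\psi+2\nu\nabla d\cdot\nabla\p_y\psi
-G-d\,\p_y\mathfrak r,\label{eq:d}\\
\cT_\mp\Gamma^\pm+\nabla(p+d\,\p_yP)&=H^\pm,\label{eq:Gamma}
\end{align}
where
\begin{align*}
H^\pm={}&-\Gamma^{\mp,1}\p_\parallel Z^\pm+\p_yP\,\nabla d
-2\nu\,\p_y\psi\,\nabla d\cdot\nabla\Sigma^\pm\\
&+F^\pm+d\,\p_y\mathcal R^\pm-(G+d\,\p_y\mathfrak r)\Sigma^\pm.
\end{align*}
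The large term $w^{\mp,2}\p_yZ^\pm$ has disappeared. The constraints become
\begin{equation}\label{eq:constraints}
\begin{aligned}
\Gamma^+-\Gamma^-&=-2\beta\,\p_y\psi\,(\p_yd,-\p_xd),\\
\diver\Gamma^\pm&=\p_xd+\p_y(E^{\pm,1}\p_xd)-\p_x(E^{\pm,1}\p_yd).
\end{aligned}
\end{equation}

Let $V^\pm=\mathbb P\Gamma^\pm$, where $\mathbb P$ is the Leray projection, and let
$\cW=\|V^+\|+\|V^-\|$. By \eqref{eq:constraints}, we have
$\Gamma^\pm=V^\pm+\nabla\pi_0+\nabla\pi_1^\pm$, where
\[
\pi_0=\Delta^{-1}\p_xd,\qquad\|\nabla\pi_0\|\le\|\p_xd\|,\qquad
\|\nabla\pi_1^\pm\|\le\|E^{\pm,1}\|_\infty\|\nabla d\|.
\]
Since $\beta\|\nabla d\|\lesssim\|\Gamma^+\|+\|\Gamma^-\|$, it follows that
\begin{equation}\label{eq:dbound}
\|\nabla d\|+\|\Gamma^\pm-V^\pm\|\lesssim\cW/\beta,\qquad
\|2\beta\p_xd-(V^{+,2}-V^{-,2})\|\lesssim\eps\cW/\beta.
\end{equation}
Write $\pi^\pm=\pi_0+\pi_1^\pm$. We have
$\cT_\mp\nabla\pi=\nabla\cT_\mp\pi-\p_j\pi\nabla Z^{\mp,j}$, with summation over $j$. Hence
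\eqref{eq:Gamma} gives
\begin{equation}\label{eq:V}
\mathbb P\cT_\mp V^\pm=\mathbb P\big[(0,\p_x\pi^\pm)+\p_j\pi^\pm\nabla E^{\mp,j}+H^\pm\big].
\end{equation}

\emph{Step 2. The energy.}
Now let $(k,\eta)$ be the Eulerian frequency. For $k\ne0$, put $r=-\eta/k$ and
$\kappa=(1+r^2)^{-1/2}$, and put $\kappa=0$ for $k=0$. Then
$|\widehat{V^{\pm,2}}|=\kappa|\widehat{V^\pm}|$. Let $\Lambda=\beta^{2/3}$, and let $\Pi$ be the
projection onto $0<|k|\le\beta T$. For a large constant $C_1$ and $k\ne0$, define
\begin{gather*}
\theta_k^+=\frac1{8|k|}+C_1\eps\mathbf 1_{|k|\le\beta T},\qquad
\theta_k^-=\frac{C_1}{\Lambda|k|},\qquad
\lambda_k^\pm=1+\frac{\Lambda\theta_k^\pm}\eps,\\
\mathfrak m^\pm=\theta_k^\pm\big(\arctan r-\arctan(r/\lambda_k^\pm)\big),
\end{gather*}
and set $\mathfrak m^\pm=0$ for $k=0$. For large $\beta$, these symbols satisfy
\begin{equation}\label{eq:m}
|\mathfrak m^\pm|\le\tfrac\pi2\theta_k^\pm\le\tfrac12,\qquad
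|\eta\mathfrak m^\pm|\le|k|\theta_k^\pm\lambda_k^\pm,\qquad
\p_r\mathfrak m^\pm\ge\theta_k^\pm\kappa^2-\eps/\Lambda.
\end{equation}
With $\mathsf V^\pm=(1-\mathfrak m^\pm)V^\pm$, the energy is
\[
\mathcal H=\av{\mathsf V^+,V^+}+\Lambda^2\av{\mathsf V^-,V^-}
\approx\|V^+\|^2+\Lambda^2\|V^-\|^2.
\]
The fields $\mathsf V^\pm$ are divergence free, and $\p_t+y\p_x$ acts as $\p_t+\p_r$ on the
Fourier side. Testing \eqref{eq:V} with $\mathsf V^\pm$ and dropping the dissipation gives
\begin{equation}\label{eq:energy}
\begin{aligned}
\frac{\dd}{\dd t}\av{\mathsf V^\pm,V^\pm}+\av{\p_r\mathfrak m^\pm V^\pm,V^\pm}
\le{}&2\av{\mathsf V^{\pm,2},\p_x\pi^\pm}+2\av{\mathsf V^\pm\cdot\nabla E^\mp,\nabla\pi^\pm}\\
&+2\av{\mathsf V^\pm,H^\pm}-2\av{E^\mp\cdot\nabla\mathfrak m^\pm V^\pm,V^\pm}.
\end{aligned}
\end{equation}

\emph{Step 3. The terms on the right.}
We use (iii) of Proposition~\ref{prop:approx} and \eqref{eq:dbound}. Let
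$\cK^\pm=\||k|^{-1/2}\kappa V^\pm\|$. Since
$|\widehat{\p_x\pi_0}|=\kappa^2|k|^{-1}|\widehat{\p_xd}|$, we have
\begin{equation}\label{eq:t1}
|\av{\mathsf V^{\pm,2},\p_x\pi_0}|\lesssim
\beta^{-1}\cK^\pm(\cK^++\cK^-)+\eps\beta^{-2}\|V^\pm\|\cW.
\end{equation}
The two terms containing $\pi_1^\pm$ are bounded by
$C\beta^{-1}(1+\|\nabla E^\mp\|_\infty)\|E^{\pm,1}\|_\infty\|V^\pm\|\cW$. For the upper and lower
signs, respectively, this is at most
\begin{equation}\label{eq:t2}
C\beta^{-1}(\eps+\eps T\omega)\|V^+\|\cW,\qquad C\beta^{-1}\eps T\omega\|V^-\|\cW.
\end{equation}
For the part $\Pi\pi_0$, we integrate by parts:
\[
\av{\mathsf V^\pm\cdot\nabla E^\mp,\nabla\Pi\pi_0}
=-\av{E^{\mp,1}\mathsf V^\pm,\nabla\p_x\Pi\pi_0}
+\av{\mathsf V^\pm\cdot\nabla E^{\mp,2},\p_y\Pi\pi_0}.
\]
The right side is at most $C(\eps+\eps T\omega)\|V^\pm\|\|\Pi\p_xd\|$. For the remaining part, we
use $\|\nabla(1-\Pi)\pi_0\|\le(\beta T)^{-1}\|\p_xd\|$. Therefore
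\begin{equation}\label{eq:t3}
|\av{\mathsf V^\pm\cdot\nabla E^\mp,\nabla\pi_0}|\lesssim
\eps\beta^{-1}\|V^\pm\|(\|\kappa\Pi V^+\|+\|V^-\|)+(\eps\beta^{-2}+\eps T\omega)\|V^\pm\|\cW.
\end{equation}
Since $\nu T^2\le1/T$, we also have
\begin{equation}\label{eq:t4}
\begin{aligned}
\|H^+\|&\lesssim\eps\|V^-\|+(\eps/\beta+\omega)\cW+T^C\mathcal F,\\
\|H^-\|&\lesssim(\eps/T+\omega)\cW+T^C\mathcal F.
\end{aligned}
\end{equation}
The constants in \eqref{eq:t1}--\eqref{eq:t4} do not depend on $C_1$.

For the last term in \eqref{eq:energy}, we use \eqref{eq:m} and $\eps^{-1}\le\eps T$. With
constants depending on $C_1$,
\[
|k|\theta_k^+\lesssim\beta\eps T,\qquad|k|\theta_k^-\lesssim1/\Lambda,\qquad
|k|\theta_k^\pm\lambda_k^\pm\lesssim\beta^2\eps T.
\]
As $|E^-|+|E^{+,2}|\lesssim\omega$ and $|E^{+,1}|\lesssim\eps$, we conclude that
\begin{equation}\label{eq:t5}
\|E^\mp\cdot\nabla\mathfrak m^\pm V^\pm\|\lesssim(\eps/\Lambda+\beta^2\eps T\omega)\|V^\pm\|.
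\end{equation}

\emph{Step 4. Conclusion.}
Add \eqref{eq:energy} for the upper sign to $\Lambda^2$ times \eqref{eq:energy} for the lower
sign. By \eqref{eq:m}--\eqref{eq:t5},
\begin{align*}
\mathcal H'+\tfrac18(\cK^+)^2&+C_1\eps\|\kappa\Pi V^+\|^2+C_1\Lambda(\cK^-)^2\\
\le{}&C\beta^{-1}(\cK^++\Lambda^2\cK^-)(\cK^++\cK^-)
+C\Lambda^2\eps\beta^{-1}\|V^-\|\|\kappa\Pi V^+\|\\
&+C(C_1)(\eps/\Lambda+\beta^2\eps T\omega)\mathcal H+T^C\mathcal F\mathcal H^{1/2}.
\end{align*}
Since $\Lambda^3=\beta^2$, Young's inequality bounds the first line on the right by
\[
\tfrac18(\cK^+)^2+C\Lambda(\cK^-)^2+C\eps\|\kappa\Pi V^+\|^2+\eps\Lambda\|V^-\|^2,
\]
with $C$ independent of $C_1$. We fix $C_1\ge C$ and obtain
\[
\mathcal H'\lesssim(\eps/\Lambda+\beta^2\eps T\omega)\mathcal H+T^C\mathcal F\mathcal H^{1/2}.
\]
The time integral of the coefficient is at most
$C\eps T(\beta^{-2/3}+\beta^{-1})\lesssim\beta^{11/30}/\eps$. Also,
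$\mathcal H(t_0)^{1/2}+\|d(t_0)\|\le T^C\cN(t_0)$. Gr\"onwall's inequality gives the asserted bound
for $\cW$. By \eqref{eq:d}, we have $\frac{\dd}{\dd t}\|d\|\le T^C(\cW+\mathcal F)$. Finally,
$\|w^\pm\|+\|\phi\|\le T^C(\cW+\|d\|)$, and $T^C\le e^{1/\eps}$. This completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:error}}

By the standard local theory, a smooth solution exists as long as $\|w^\pm\|_{H^3}$ stays bounded.
Assume that $\|w^\pm\|_{H^3}\le1$ and $\cN\le2^{-M/2}$ on $[0,t]$. The $H^3$ energy estimate for
\eqref{eq:w} gives
\[
\frac{\dd}{\dd t}\sum_\pm\|w^\pm\|_{H^3}^2+2\nu\sum_\pm\|\nabla w^\pm\|_{H^3}^2
\le T^C\sum_\pm\|w^\pm\|_{H^3}^2+T^C4^{-M}.
\]
Since $\nu\ge\beta^{-A}$, interpolation bounds the first term on the right by
$\nu\sum_\pm\|\nabla w^\pm\|_{H^3}^2+T^{C'}\cN^2$. Integration in time yields
\begin{equation}\label{eq:H3}
\|w^\pm\|_{H^3}\le T^C(\cN+2^{-M}).
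\end{equation}
As $\|\nabla\phi\|\lesssim\|w^\pm\|$, it follows that
$\mathcal F\le T^C(\cN^2+2^{-M})\le2T^C2^{-M}$. Recall that $M\approx\beta^{12/30}/\eps$. For large
$\beta$, Lemma~\ref{lem:linear} therefore gives $\cN\le2^{-3M/4}$. By \eqref{eq:H3}, we get
$\|w^\pm\|_{H^3}\le2^{-M/3}$. Both assumptions are improved, and the estimate extends to
$[0,t_K]$.\qed

\subsection{Proof of Corollary~\ref{cor:threshold}}

Let $0<\gamma<1/6$ and $C,a>0$. Apply Theorem~\ref{thm:main} with $\delta=\gamma a$. For small
$\nu$, the first bound in \eqref{eq:weakstab} fails by \eqref{eq:reversal}. The second fails for
the same solution, because $(t'')^a\|u^2(t'')\|_{L^2}\ge\nu^{\gamma-\gamma a}$. Hence
$\gamma_*\ge1/6$. If $N>10$ and $|\beta|\ge2/3$, then \eqref{eq:WYZ} gives both bounds for every
$\gamma>1/3$ and all small $\nu$.\qed

\end{document}
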